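\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\II}{\mathrm{II}}
\newcommand{\wO}{\widetilde O}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Fix}{Fix}

\title{Top-weight cohomology of moduli spaces of polarized K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the asymptotic size of the top-weight rational cohomology of the moduli space $F_{2d}$ of K3 surfaces of degree $2d$. It has order $d^9$, and all but $o(d^9)$ of it lies in $H^{28}$. We also construct at least a constant times $d^8$ independent top-weight classes in each of the degrees $30$, $32$, $34$ for all large $d$, and in every degree from $29$ to $36$ for large $d$ divisible by $9$.
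\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A polarized K3 surface of degree $2d$ is a K3 surface with $ADE$ singularities together with a primitive ample line bundle of square $2d$. The coarse moduli space $F_{2d}$ is a $19$-dimensional arithmetic quotient of a type IV domain. Its rational cohomology carries a mixed Hodge structure with weights at most $38$. We study the numbers
\[
t_k(d)=\dim \Gr^W_{38}H^k(F_{2d},\Q).
\]

This part of the cohomology records how K3 surfaces degenerate. It is the reduced homology of the dual complex $\Delta_d$ of the boundary of a toroidal compactification. Odaka and Oshima \cite{OO} interpret the points of $\Delta_d$ as tropical K3 surfaces.

\begin{problem}\label{prob:main}
Find the size of the top-weight cohomology of $F_{2d}$, and the degrees in which it occurs.
\end{problem}

The corresponding question was studied for curves by Chan, Galatius and Payne \cite{CGP}, and for abelian varieties in \cite{BBCMMW}. For a general locally symmetric variety, the relation between the weight filtration and the boundary goes back to Harris and Zucker \cite{HZ}. Odaka and Oshima \cite[Sec.~2.4]{OO} proposed to compute the top weight from the strata of the boundary complex. Assaf, Brandt, Bruce, Chan and Vlad \cite{ABBCV} turned this into a spectral sequence and applied it to unitary groups and to Siegel varieties with level structure. We are not aware of an earlier growth result for the numbers $t_k(d)$. They all vanish for $d=1$. For large $d$ we prove the following.

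\begin{theorem}\label{thm:intro}
As $d\to\infty$:
\begin{enumerate}
\item $t_{28}(d)\asymp d^9$, and $t_k(d)=o(d^9)$ for $k\ne28$.
\item $t_k(d)\gg d^8$ for $k=30,32,34$.
\item Along multiples of $9$, one has $t_k(d)\gg d^8$ for all $29\le k\le36$.
\end{enumerate}
Moreover, $t_{36}(d)>0$ for every $d$ which is not squarefree. For such $d$, the highest degree in which $F_{2d}$ has rational cohomology is $36$.
\end{theorem}

Theorem~\ref{thm:main} gives an asymptotic formula for $t_{28}(d)$ and explicit constants in the lower bounds. This settles the first half of Problem~\ref{prob:main} asymptotically. Our answer to the second half is partial. We do not decide whether $t_k(d)$ vanishes for $20\le k\le27$, nor, for general $d$, whether it vanishes for $k=29,31,33,35,36$.

Outside a finite set, $\Delta_d$ is a disjoint union of hyperbolic $18$-orbifolds, attached to the lattices $L_m=U\oplus E_8^{2}\oplus\langle-2m\rangle$. So the work lies in the next problem.

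\begin{problem}
Estimate the compactly supported cohomology of the hyperbolic orbifolds attached to $L_d$.
\end{problem}

We treat all $d$ at once by realizing $L_d$ as the orthogonal complement of a vector in the unimodular lattice $\II_{2,18}$. The cusps which we use correspond to vectors in $\II_{1,17}$. In both lattices the vectors of square $2d$ become equidistributed.

In the first lattice, equidistribution gives Benjamini--Schramm convergence in the sense of \cite{Seven}. We then get part (1) from a theorem of Abert, Bergeron, Biringer and Gelander \cite{ABBG}, after an estimate for the torsion. In the second lattice, it shows that most cohomology classes on the cusp cross-sections have Hecke eigenvalues which cannot occur in a unitary representation. Such classes do not extend to the orbifold, so their coboundaries are nonzero. This argument belongs to Harder's theory of Eisenstein cohomology \cite{Har}. The use of local non-unitarity is familiar from the Langlands--Shahidi method, see \cite{Kim}, and power sums of Satake parameters are used in the same way in density estimates such as those of \cite{MaT}.

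Section~\ref{sec:boundary} describes the cusps and the complex $\Delta_d$, and produces the classes of degree $36$. Section~\ref{sec:equi} contains the equidistribution results. Section~\ref{sec:middle} treats the middle cohomology of the hyperbolic orbifolds, and Section~\ref{sec:hecke} the classes coming from their cusps. The main theorem is proved in Section~\ref{sec:main}, and Section~\ref{sec:example} gives two examples of small degree.

\section{Cusps and the boundary complex}\label{sec:boundary}

\subsection{Lattices and hyperbolic orbifolds}

Root lattices are negative definite. For an even lattice $S$, let $\wO(S)$ be the group of isometries acting trivially on $S^*/S$. Let $P_d(S)$ be the set of primitive vectors of square $2d$.

We use two standard facts from \cite{Nik}. If $X$ is even unimodular and $v\in P_d(X)$, then restriction identifies the stabilizer $O(X)_v$ with $\wO(v^\perp)$. If moreover $X$ contains $U^2$, then $O(X)$ is transitive on $P_d(X)$. For $X=\II_{2,18}$ the complement $v^\perp$ is $L_d$. For $X=\II_{3,19}$ it is $\Lambda_d=U\oplus L_d$.

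Let $\bH$ be the space of positive lines in $L_d\otimes\R$, a hyperbolic $18$-space. Let $\wO^+(L_d)$ be the index $2$ subgroup of $\wO(L_d)$ preserving each of the two cones of positive vectors. Put
\[
M_d=\wO(L_d)\backslash\bH,\qquad M_d^+=\wO^+(L_d)\backslash\bH .
\]
For $d>1$ we have $-1\notin\wO(L_d)$. So the action is faithful and $M_d^+\to M_d$ has degree $2$. We write $h^j_c$ for the dimension of the $j$-th compactly supported rational cohomology group of the underlying space.

Call a cusp \emph{split} if it is represented by an isotropic vector $e\in L_d$ with $e\cdot L_d=\Z$. For $v\in P_d(\II_{1,17})$ put $N_v=v^\perp$. This is a negative definite lattice of rank $17$.

\begin{lemma}\label{lem:split}
Let $d>1$. The split cusps of $M_d$, the split cusps of $M_d^+$, and the $O(\II_{1,17})$-orbits in $P_d(\II_{1,17})$ are in natural bijection. The cusp of $M_d^+$ given by $v$ comes from a splitting $L_d\simeq U\oplus N_v$. Its cross-section is
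\[
\big((N_v\otimes\R)/N_v\big)\big/\,\wO(N_v),
\]
and the deck involution of $M_d^+\to M_d$ acts on it by $-1$.
\end{lemma}

\begin{proof}
A cusp of $M_d$ is an $O(\II_{2,18})$-orbit of pairs $(v,\Z e)$, where $v\in P_d(\II_{2,18})$ and $e\in v^\perp$ is primitive isotropic. It is split exactly when $e$ lies in a copy of $U$ orthogonal to $v$. Then $v\in U^\perp\simeq e^\perp/e\simeq\II_{1,17}$, and the orbit of the pair and the orbit of $v$ in $\II_{1,17}$ determine each other.

The stabilizer of $\Z e$ in $\wO(L_d)$ is $(\{\pm1_U\}\times\wO(N_v))\ltimes N_v$, where $N_v$ acts by Eichler transformations. The element $-1_U$ exchanges the two positive cones and acts on the translations by $-1$. This gives the remaining statements.
\end{proof}

\subsection{The $0$-cusps of $F_{2d}$}

By the Torelli theorem, $F_{2d}$ is the quotient of one component of the period domain of $\Lambda_d$ by its stabilizer in $\wO(\Lambda_d)$. The $0$-cusps and $1$-cusps are the orbits of primitive isotropic sublattices $I$ and $J$ of rank $1$ and $2$. The stabilizer of $I$ acts on a positive cone $C_I\subset(I^\perp/I)\otimes I\otimes\R$. Denote by $M_I$ the quotient of $C_I/\R_{>0}$ by this action. The list of $0$-cusps is due to Scattone \cite{Sca}. We include the argument because we need the stabilizers.

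\begin{lemma}\label{lem:zero}
Each $0$-cusp has an invariant $f\ge1$ with $f^2\mid d$. For each such $f\le2$ there is one cusp, and $M_I=M_{d/f^2}$. For each such $f\ge3$ there are $\varphi(f)/2$ cusps, and $M_I=M^+_{d/f^2}$.
\end{lemma}

\begin{proof}
Write $\Lambda_d=v^\perp$ and $I=\Z e$. Choose a splitting $\II_{3,19}=U\oplus\II_{2,18}$ with $e\in U$. Then
\[
v=ae+fw,\qquad w\in P_{d/f^2}(\II_{2,18}),\quad\gcd(a,f)=1,
\]
and the lattice $I^\perp/I$, formed in $\Lambda_d$, is $w^\perp\simeq L_{d/f^2}$.

The stabilizer of $\Z e$ in $O(\II_{3,19})$ is $(\{\pm1_U\}\times O(\II_{2,18}))\ltimes\II_{2,18}$. It is transitive on the possible $w$, and its translations change $a$ by arbitrary multiples of $f$. Hence the $\wO(\Lambda_d)$-orbits of lines $I$ are classified by $f$ and $a\in(\Z/f)^\times/\pm1$.

A pair $(\epsilon,h)\in\{\pm1_U\}\times O(\II_{2,18})$ is the linear part of an element fixing $v$ exactly when $hw=w$ and $\epsilon a\equiv a\pmod f$. This element preserves the component of the period domain exactly when $\epsilon h$ preserves the positive cones of $w^\perp$. Some elements with $\epsilon=1$ fail to do so. Thus the orbits do not split when we pass to the stabilizer of the component.

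If $f\le2$, both signs $\epsilon$ are allowed, so every $h\in\wO(L_{d/f^2})$ occurs. If $f\ge3$, then $\epsilon=1$ and $h\in\wO^+(L_{d/f^2})$.
\end{proof}

\subsection{The boundary complex}

Let $\Delta_d$ be the link of the cone complex of a toroidal compactification of $F_{2d}$. We need the following case of the general theory, see \cite[Sec.~2.4]{OO} and \cite[Sec.~1]{ABBCV}. Since $\Lambda_d$ has odd rank, replacing $g$ by $\det(g)g$ puts our group inside the connected orthogonal group, as these references require.

\begin{theorem}\label{thm:trop}
One has $t_k(d)=\dim\widetilde H^{37-k}(\Delta_d,\Q)$. The space $\Delta_d$ is compact and contains a finite set $Z=\{z_J\}$ indexed by the $1$-cusps, with
\[
\Delta_d\setminus Z=\bigsqcup_{0\text{-cusps }I}M_I .
\]
For $I\subset J$, a geodesic ray in $M_I$ going out to the cusp $J/I$ converges to $z_J$.
\end{theorem}

\begin{corollary}\label{cor:formula}
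For $k\le35$ and $j=37-k$,
\[
t_k(d)=\sum_{f^2\mid d,\ f\le2}h_c^j(M_{d/f^2})+\sum_{f^2\mid d,\ f\ge3}\frac{\varphi(f)}2\,h_c^j(M^+_{d/f^2}).
\]
Also, $t_k(d)=0$ for $k\le19$, and $H^k(F_{2d},\Q)=0$ for $k\ge37$.
\end{corollary}

\begin{proof}
The formula follows from Lemma~\ref{lem:zero} and the exact sequence of the pair $(\Delta_d,Z)$. The summands vanish for $j>18$. They also vanish for $j=18$, because the groups contain reflections in $(-2)$-vectors, which reverse orientation. The last statement is the bound of Borel and Serre \cite{BS}: the real dimension is $38$ and the $\Q$-rank is $2$.
\end{proof}

Let $h(d)$ be the number of $O(\II_{1,17})$-orbits in $P_d(\II_{1,17})$.

\begin{proposition}\label{prop:36}
For $f\ge2$ and $d\ge1$ one has $t_{36}(f^2d)\ge h(d)-1\ge1$.
\end{proposition}

\begin{proof}
Write $\II_{3,19}=U\oplus U\oplus\II_{1,17}$, with primitive isotropic vectors $e_1,e_2$ in the two copies of $U$. For $w\in P_d(\II_{1,17})$ put $v=e_1+fw$ and $J=\langle e_1,e_2\rangle\subset v^\perp$. The image of $v$ in $J^\perp/J=\II_{1,17}$ is $fw$, so inequivalent vectors $w$ give different points $z_1,\dots,z_{h(d)}$ of $Z$. The lines $\Z e_2$ and $\Z e_1$ define $0$-cusps $I$ and $I'$ with invariants $1$ and $f$. By the proof of Lemma~\ref{lem:zero}, these do not depend on $w$.

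For $b\ge2$ let $\gamma_b$ be a loop going from $z_1$ to $z_b$ through $M_I$ and returning through $M_{I'}$. For $a\ge2$ choose a continuous real function on $M_I\cup Z$ equal to $1$ at $z_a$ and to $0$ on the rest of $Z$. Reduce it modulo $\Z$ and extend it by zero to $\Delta_{f^2d}$. The resulting map to $\R/\Z$ has degree $\delta_{ab}$ on $\gamma_b$. So the loops are independent in homology.

Finally, $h(d)\ge2$, since both $E_8^2\oplus\langle-2d\rangle$ and $D_{16}^+\oplus\langle-2d\rangle$ occur as $N_w$.
\end{proof}

\section{Equidistribution}\label{sec:equi}

\subsection{Masses}

Put
\[
\psi_n(d)=d^n\prod_{\ell\mid d,\ \ell\text{ prime}}(1+\ell^{-n}),\qquad c_n=2^{-n}\prod_{i=1}^n|\zeta(1-2i)| .
\]
Note that $\sum_{f^2\mid d}\psi_n(d/f^2)=\sigma_n(d)$ is the usual divisor sum.

Let $(X,n)$ be $(\II_{1,17},8)$ or $(\II_{2,18},9)$. Put $G=O(X\otimes\R)$, and let $H$ be the stabilizer of a point $u$ on the quadric $Q=\{x^2=2\}$. The set
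\[
Y_d=\{O(X)g\ :\ \sqrt d\,gu\in P_d(X)\}\subset O(X)\backslash G
\]
is a union of closed $H$-orbits, one for each $O(X)$-orbit in $P_d(X)$. A Haar measure on $H$ gives a measure $\nu_d$ on $Y_d$. The next statement is classical.

\begin{theorem}\label{thm:equi}
One has $\nu_d(Y_d)=\psi_n(d)\,\nu_1(Y_1)$. As $d\to\infty$, the measures $\nu_d/\nu_d(Y_d)$ converge weakly to the invariant probability measure on $O(X)\backslash G$.
\end{theorem}

\begin{proof}
For every prime $\ell$, the lattice $X\otimes\Z_\ell$ is a sum of $n+1$ hyperbolic planes. So the singular series of the equation $x^2/2=d$ is $\sigma_n(d)/(d^n\zeta(n+1))$. The circle method \cite[Thm.~4]{HB} gives, for smooth compactly supported $w$ on $Q$,
\[
\sum_{v\in X,\ v^2=2d}w(v/\sqrt d)=\sigma_n(d)\int_Qw\,d\mu+O_w(d^{\,n-1}).
\]
Here $\mu$ is a $G$-invariant measure independent of $d$ and $w$. Give $G$ the Haar measure determined by $\mu$ and the measure on $H$. Siegel's mass formula \cite{Sie} says that the $H$-orbits attached to all vectors of square $2d$ have total volume $\sigma_n(d)\vol(O(X)\backslash G)$. By M\"obius inversion, both formulas hold for primitive vectors with $\psi_n$ in place of $\sigma_n$. This proves the first claim.

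For $\Phi\in C_c^\infty(G)$, put $w(gu)=\int_H\Phi(gh)\,dh$. The integral of $\sum_{\gamma\in O(X)}\Phi(\gamma g)$ against $\nu_d$ is $\sum_{v\in P_d(X)}w(v/\sqrt d)$. So the normalized measures converge on compactly supported functions to the invariant probability measure. Since all these measures have mass $1$, they converge weakly.
\end{proof}

For $d=1$ the complements $v^\perp$ have determinant $\pm2$ and rank $2n+1$. Their mass (for $n=8$) and the absolute value of the Euler characteristic of their orthogonal group (for $n=9$) equal $c_n$, by Siegel's formula; see \cite{Gro} for the expression in zeta values. Theorem~\ref{thm:equi} therefore gives
\begin{equation}\label{eq:mass}
\sum_{v\in O(\II_{1,17})\backslash P_d(\II_{1,17})}\frac1{|\wO(N_v)|}=c_8\psi_8(d),\qquad \chi\big(\wO(L_d)\big)=-c_9\psi_9(d).
\end{equation}
Here $\chi$ is the rational Euler characteristic of a group. In particular $\vol M_d\asymp d^9$.

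\subsection{The thin part}

For $\Gamma\subset\wO(L_d)$, call a point of $\Gamma\backslash\bH$ \emph{$R$-thin} if a nontrivial element of $\Gamma$ moves one of its lifts by at most $R$.

\begin{proposition}\label{prop:thin}
For fixed $R$, the $R$-thin part of $M_d$ has volume $o(d^9)$.
\end{proposition}

\begin{proof}
Take $X=\II_{2,18}$. Then $H=O(1,18)$ and $Y_d$ is a single orbit. Fix a point $o$ in the hyperbolic space of $u^\perp$. The quotient of $Y_d$ by the stabilizer of $o$ is $M_d$, and $\nu_d$ descends to a multiple of the volume.

Let $B_R\subset H$ be the compact set of elements moving $o$ by at most $R$. The preimage of the $R$-thin part is the intersection of $Y_d$ with
\[
Z_R=\{O(X)g\ :\ g^{-1}\gamma g\in B_R\text{ for some }1\ne\gamma\in O(X)\}.
\]
This set does not depend on $d$. It is closed, since only finitely many $\gamma$ occur for $g$ in a compact set. It has measure zero, since $g^{-1}\gamma g\in H$ forces $gu$ to lie in the proper subspace fixed by $\gamma$. Weak convergence now gives $\nu_d(Z_R)/\nu_d(Y_d)\to0$.
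\end{proof}

\subsection{Cusps with few symmetries}

From now on, $p$ is the least prime not dividing $2d$. Then $p\ge3$ and $p=O(\log d)$. In this subsection $X=\II_{1,17}$.

\begin{definition}
A vector $v\in P_d(X)$ is \emph{$A$-rigid} if the identity is the only $\gamma\in O(X\otimes\Q)$ with $\gamma v=v$ and $p^A\gamma X\subset X$.
\end{definition}

\begin{proposition}\label{prop:rigid}
For a fixed integer $A\ge0$, there are at least $(1-o(1))c_8\psi_8(d)$ orbits of $A$-rigid vectors.
\end{proposition}

\begin{proof}
Give the orbit of $v$ the mass $1/|\wO(N_v)|\le1$. Fix $\eta>0$. By Theorem~\ref{thm:equi} and \eqref{eq:mass}, there is a compact $\Omega\subset Q$ such that, for large $d$, the orbits meeting $\sqrt d\,\Omega$ have mass at least $(1-\eta)c_8\psi_8(d)$. It suffices to show that $\sqrt d\,\Omega$ contains $o(d^8)$ vectors which are not $A$-rigid.

The isometries fixing some point of $\Omega$ form a compact subset of $G$. So the integer matrix $p^A\gamma$ has entries $O(p^A)$, and there are $O(p^{324A})$ possible $\gamma$. For each $\gamma\ne1$, the fixed vectors lie in a hyperplane $\{\lambda=0\}$.

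We count the vectors of $X\cap\sqrt d\,\Omega$ in this hyperplane, using coordinates adapted to $X=U\oplus E_8^2$. Suppose first that $\lambda$ is nonzero on $E_8^2$. Choose three coordinates of $E_8^2$, one of which occurs in $\lambda$, and fix the other $15$ coordinates. The remaining vector lies on a plane section of an ellipsoid. Eliminating the coordinate which occurs in $\lambda$ leaves an integer point on a plane ellipse, possibly degenerate to a point. If $\lambda$ vanishes on $E_8^2$, there are $O(\sqrt d)$ choices for the component in $U$. Fixing $14$ further coordinates again leaves an ellipse.

In both cases there are $O(d^{15/2})$ ellipses, each of diameter $O(\sqrt d)$. By Jarn\'ik's theorem \cite{Jar}, a strictly convex curve of length at most $T\ge1$ contains $O(T^{2/3})$ integer points. The total is $O(p^{324A}d^{15/2+1/3})=o(d^8)$.
\end{proof}

\section{The middle cohomology}\label{sec:middle}

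A sequence of finite volume hyperbolic manifolds converges to $\bH$ in the sense of Benjamini and Schramm if, for every $R$, the proportion of the volume which is $R$-thin tends to zero. We use the following result.

\begin{theorem}[\cite{ABBG}]\label{thm:abbg}
If finite volume hyperbolic $18$-manifolds $W_d$ converge to $\bH$ in this sense, then $b_j(W_d)=o(\vol W_d)$ for $j\ne9$.
\end{theorem}

Indeed, \cite[Thm.~1.1]{ABBG} says that $b_j/\vol$ converges along every convergent sequence. To find the limit, interlace the sequence with a residual tower of closed manifolds, for which the limit is known by \cite{DW}. Our groups have torsion, so we need a further argument.

\begin{proposition}\label{prop:middle}
Let $\Gamma$ be $\wO(L_d)$ or $\wO^+(L_d)$. Then
\[
h_c^9(\Gamma\backslash\bH)=|\chi(\Gamma)|+o(d^9),\qquad h_c^j(\Gamma\backslash\bH)=o(d^9)\quad\text{for }j\ne9 .
\]
\end{proposition}

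\begin{proof}
Let $\Gamma'\subset\Gamma$ consist of the elements which are trivial on $L_d/3L_d$ and preserve the orientation of $\bH$. It is torsion free, and $\Sigma=\Gamma/\Gamma'$ has order bounded independently of $d$. By Proposition~\ref{prop:thin}, Theorem~\ref{thm:abbg} applies to $W=\Gamma'\backslash\bH$. Since $H_c^j(\Gamma\backslash\bH,\Q)=H_c^j(W,\Q)^\Sigma$, Poincar\'e duality on $W$ gives the claim for $j\ne9$.

By the Lefschetz formula for maps of finite order,
\[
\sum_j(-1)^jh_c^j(\Gamma\backslash\bH)=\frac1{|\Sigma|}\sum_{g\in\Sigma}\chi_c(\Fix g).
\]
The identity contributes $\chi(\Gamma)$. It remains to prove that $\chi_c(\Fix g)=o(d^9)$ for $g\ne1$.

If an element of $\Gamma'$ has translation length $l>0$, then $\pm e^l$ is an eigenvalue of an integer matrix of size $19$ whose other eigenvalues have modulus at most $1$. For $l\le1$ there are finitely many such characteristic polynomials. So we can fix $\varepsilon>0$, independent of $d$, smaller than the Margulis constant and than the length of any closed geodesic in $W$.

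The eigenvalues of a parabolic element of $\Gamma'$ are roots of unity congruent to $1$ modulo $3$. Such an element is therefore unipotent. Thus the set of points of $W$ lying on an essential loop of length less than $\varepsilon$ is a disjoint union of standard cusps $T\times(y_0,\infty)$, where $T$ is a flat torus and the metric is $(dx^2+dy^2)/y^2$. Let $W_0$ be the compact set obtained from $W$ by removing the parts $y>2y_0$. Essential loops through points of $W_0$ have length at least $\varepsilon/2$.

Let $V$ be a component of $\Fix g$. It is totally geodesic, and inside each cusp it is a union of vertical rays. Hence $V$ meets $W_0$. If $\dim V\le1$, then $|\chi_c(V)|\le1$. If $\dim V\ge2$, integration in $y$ gives $\vol V\le2\vol(V\cap W_0)$. The Gauss--Bonnet theorem then gives $|\chi_c(V)|\ll\vol(V\cap W_0)$.

Choose a maximal $\varepsilon/10$-separated subset $S$ of $\Fix g\cap W_0$. The ball of radius $\varepsilon/10$ about a point of $S$ is embedded and meets $\Fix g$ in a single geodesic disc. These discs cover $\Fix g\cap W_0$. Therefore $|\chi_c(\Fix g)|\ll|S|$.

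The balls of radius $\varepsilon/20$ about the points of $S$ are disjoint and have a fixed volume. The map $g$ moves their points by less than $\varepsilon$, so they lie over the $\varepsilon$-thin part of $M_d$. By Proposition~\ref{prop:thin}, $|S|=o(d^9)$.
\end{proof}

\section{Cohomology classes coming from the cusps}\label{sec:hecke}

\subsection{Unramified representations}

Let $S$ be a unimodular $\Z_p$-lattice of rank $2r+1$. Let $\cH_r$ be the Hecke algebra of $O(S\otimes\Q_p)$ with respect to $O(S)$, where $O(S)$ has volume $1$. Since the rank is odd, this is the spherical Hecke algebra of the split group $SO(2r+1)$.

The Satake isomorphism identifies $\cH_r$ with the Laurent polynomials in $z_1,\dots,z_r$ which are invariant under permutations and inversions. So a character of $\cH_r$ is given by a multiset $\{z_1^{\pm1},\dots,z_r^{\pm1}\}$, its \emph{parameter}. Let $T_m\in\cH_r$ correspond to $\sum_a(z_a^m+z_a^{-m})$. Then
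\begin{equation}\label{eq:Tm}
\operatorname{supp}T_m\subset\{g\ :\ p^mg^{\pm1}S\subset S\},\qquad \|T_m\|_{L^2}\le2r .
\end{equation}
The first fact is the triangularity of the Satake transform. The second holds because the spherical Plancherel measure is a probability measure on $|z_1|=\dots=|z_r|=1$. See \cite{Mac} for both.

We also need the following part of the classification of the unramified unitary dual.

\begin{theorem}[\cite{BM,MuT}]\label{thm:unitary}
The parameter of an irreducible unramified unitarizable representation of split $SO(2r+1,\Q_p)$ is a union of strings
\[
zp^{-(m-1)/2},\ zp^{-(m-3)/2},\ \dots,\ zp^{(m-1)/2}\qquad\text{with }p^{-1}<|z|<p .
\]
\end{theorem}

In particular, if such a parameter contains $p^s$ with $s\ge1$, then it contains $p^{s-1}$, because $p^s$ cannot be the first term of its string.

\subsection{The Hecke action on the boundary}

Fix $1\le i\le7$ and put $s=17/2-i\ge3/2$. In the rest of this section $d>1$, and cohomology has complex coefficients. Let $\partial M_d^+$ be the Borel--Serre boundary of $M_d^+$, the disjoint union of the cusp cross-sections. There is an exact sequence
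\begin{equation}\label{eq:exact}
H^i(M_d^+)\longrightarrow H^i(\partial M_d^+)\xrightarrow{\ \delta\ }H_c^{i+1}(M_d^+).
\end{equation}
Let $B\subset H^i(\partial M_d^+)$ be the sum of the contributions of the split cusps.

Put $G_p=O(L_d\otimes\Q_p)$ and $K_p=O(L_d\otimes\Z_p)$. Let $\Gamma^{(p)}$ be the group of isometries of $L_d[1/p]$ which preserve the positive cones and act trivially on $L_d^*/L_d$. For a compact open subgroup $K\subset G_p$ put
\[
M(K)=\Gamma^{(p)}\backslash(\bH\times G_p/K).
\]
The lattice $L_d$ is unique in its genus, and $O(L_d)$ surjects onto the isometry group of its discriminant form \cite[Thm.~1.14.2]{Nik}. It follows that $\Gamma^{(p)}$ is transitive on $G_p/K_p$, so $M(K_p)=M_d^+$. The group $G_p$ acts on the tower of the $M(K)$ and on their Borel--Serre boundaries. Thus the first map in \eqref{eq:exact} is a map of $\cH_9$-modules.

\begin{lemma}\label{lem:unitary}
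Every character of $\cH_9$ occurring in $H^i(M_d^+)$ comes from an irreducible unitarizable unramified representation.
\end{lemma}

\begin{proof}
On a finite volume hyperbolic $n$-manifold, the $L^2$ harmonic $i$-forms map isomorphically onto $H^i$ when $i<(n-1)/2$ \cite{Zuc,MP}. Taking invariants in a finite cover gives the same for the orbifolds $M(K)$. Hence the $L^2$ product, multiplied by $\vol K$, makes $\varinjlim_KH^i(M(K))$ an admissible unitarizable representation of $G_p$. Its space of $K_p$-invariants is $H^i(M_d^+)$.
\end{proof}

Consider a splitting $L_d=U\oplus N$ and a primitive isotropic vector $e\in U$. Every cusp in the $\Gamma^{(p)}$-orbit of $\Q e$ is split, since its divisibility is a power of $p$ dividing $2d$. Let $B_N\subset B$ be the contribution of the cusps in this orbit. It is an $\cH_9$-submodule, and $B$ is a direct sum of submodules of this form.

Put $G_N=O(N\otimes\Q_p)$ and $K_N=O(N\otimes\Z_p)$. Let $\Gamma_N$ be the group of isometries of $N[1/p]$ acting trivially on $N^*/N$. As $N$ is definite, $\Gamma_N$ is discrete and cocompact in $G_N$, and it acts unitarily on $E=\bigwedge^i(N\otimes\C)^*$. Define
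\[
\cA_N=\{\phi\colon G_N/K_N\to E\ :\ \phi(\gamma g)=\gamma\phi(g)\text{ for }\gamma\in\Gamma_N\}.
\]
This is a finite-dimensional Hilbert space, with $\|\phi\|^2=\int_{\Gamma_N\backslash G_N}|\phi|^2$. It is an orthogonal sum of eigenspaces of $\cH_8$.

\begin{lemma}\label{lem:boundary}
There is an isomorphism $B_N\simeq\cA_N$ under which the cusps correspond to the double cosets in $\Gamma_N\backslash G_N/K_N$, and $\Z e$ corresponds to $\Gamma_NK_N$. An eigenvector of $\cH_8$ with parameter $\{z_a^{\pm1}\}$ is an eigenvector of $\cH_9$ with parameter $\{p^{\pm s}\}\cup\{z_a^{\pm1}\}$.
\end{lemma}

\begin{proof}
The stabilizers of $\Q e$ in $G_p$ and in $\Gamma^{(p)}$ are
\[
P=(\Q_p^\times\times G_N)\ltimes(N\otimes\Q_p),\qquad P_\Gamma=(p^\Z\times\Gamma_N)\ltimes N[1/p].
\]
Here $(t,h)$ multiplies $e$ by $t$ and acts on the translations by $th$. The part of $\partial M(K)$ in question is $P_\Gamma\backslash((N\otimes\R)\times G_p/K)$.

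Since $N[1/p]$ is dense in $N\otimes\Q_p$, the quotient by $N[1/p]$ alone is a disjoint union of tori indexed by $(N\otimes\Q_p)\backslash G_p/K$. Translation-invariant forms identify $H^i$ of each torus with $E$. The group $p^\Z\times\Gamma_N$ permutes these tori with finite stabilizers. So the cohomology is the space of functions $\phi\colon(N\otimes\Q_p)\backslash G_p/K\to E$ with
\[
\phi\big((p^a,\gamma)g\big)=p^{-ai}\,\gamma\phi(g)\qquad(a\in\Z,\ \gamma\in\Gamma_N),
\]
and $G_p$ acts on the limit by right translation.

Take $K=K_p$. Since $G_p=PK_p$, restriction to $G_N$ identifies this space with $\cA_N$, and $\phi((t,h))=|t|_p^i\,\phi(h)$. The modulus character of $P$ is $|t|_p^{17}$. Thus $\phi$ is a spherical vector in a representation obtained by normalized induction from $P$, with $\Q_p^\times$ acting by $|t|_p^{i-17/2}=|t|_p^{-s}$. The formula for the parameter follows from the compatibility of the Satake transform with induction.
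\end{proof}

In particular, $B$ is a sum of eigenspaces of $\cH_9$.

\begin{definition}
Let $B'\subset B$ be the sum of the eigenspaces with parameter $\{p^{\pm s}\}\cup\{z_a^{\pm1}\}$ such that $p^{-1/2}<|z_a|<p^{1/2}$ for all $a$.
\end{definition}

\begin{corollary}\label{cor:inject}
The map $\delta$ is injective on $B'$.
\end{corollary}

\begin{proof}
By \eqref{eq:exact}, $B'\cap\ker\delta$ is a subquotient of the $\cH_9$-module $H^i(M_d^+)$. Suppose that it is nonzero, and take the parameter of an eigenvector in it. This parameter contains $p^s$. By Lemma~\ref{lem:unitary} and Theorem~\ref{thm:unitary}, it also contains $p^{s-1}\ge p^{1/2}$. This contradicts the definition of $B'$.
\end{proof}

\subsection{Counting the classes}

\begin{proposition}\label{prop:cusp}
For $1\le i\le7$,
\[
h_c^{i+1}(M_d^+)\ge(1-o(1))\binom{17}{i}c_8\psi_8(d).
\]
For even $i$ the same bound holds for $h_c^{i+1}(M_d)$.
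\end{proposition}

\begin{proof}
For even $i$, the deck involution is trivial on $B$ by Lemma~\ref{lem:split}, so $\delta(B)$ lies in $H_c^{i+1}(M_d)$. By Corollary~\ref{cor:inject}, both claims follow from the same lower bound for $\dim B'$.

Let $\Pi$ be the projection of $B$ onto $B'$ along the other eigenspaces. Then $\dim B'$ is the sum, over the split cusps, of the traces of the diagonal blocks of $\Pi$. On each $\cA_N$ the projection $\Pi$ is orthogonal, and different cusps give orthogonal summands. So every block has nonnegative trace. We show that the block is close to the identity at most cusps.

There is an absolute constant $C$ such that any complex numbers $w_1,\dots,w_{16}$ satisfy
\[
\max_a|w_a|\le C\max\Big(1,\ \max_{1\le k\le16}\Big|\sum_aw_a^k\Big|\Big).
\]
Indeed, if the maximum on the right is $D$, then by Newton's identities the $k$-th coefficient of $\prod_a(x-w_a)$ is $O(D^k)$.

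Fix $m$ with $3^{m/2}>C$. An eigenvector of $\cH_8$ killed by $\Pi$ has an entry of modulus at least $p^{1/2}\ge\sqrt3$ in its parameter. Applying the inequality to the $m$-th powers of the entries gives
\begin{equation}\label{eq:amplify}
\|(1-\Pi)\phi\|^2\le C^2\,3^{-m}\sum_{k=1}^{16}\|T_{km}\phi\|^2\qquad\text{for all }\phi\in\cA_N .
\end{equation}

Now let $v\in P_d(\II_{1,17})$ be $32m$-rigid, and put $N=N_v$. An element $\gamma\in\Gamma_N$ extends to an isometry of $\II_{1,17}[1/p]$ fixing $v$. Over $\Z_p$, the lattice $\II_{1,17}$ is the direct sum of $N$ and $\Z v$. Hence
\begin{equation}\label{eq:free}
\gamma\in\Gamma_N,\quad p^{32m}\gamma N\subset N\quad\Longrightarrow\quad\gamma=1 .
\end{equation}
In particular $\wO(N)$ is trivial, and this cusp contributes a full copy of $E$ to $B$.

A unit vector $w\in E$ corresponds to the unit vector $\phi_w\in\cA_N$ supported on $\Gamma_NK_N$ with $\phi_w(1)=w$. We have
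\[
(T_{km}\phi_w)(g)=\sum_{\gamma\in\Gamma_N}T_{km}(g^{-1}\gamma)\,\gamma w .
\]
For $k\le16$, at most one term is nonzero for each $g$, by \eqref{eq:Tm} and \eqref{eq:free}. Unfolding the integral gives $\|T_{km}\phi_w\|=\|T_{km}\|_{L^2}\le16$. By \eqref{eq:amplify},
\[
\langle\Pi\phi_w,\phi_w\rangle\ge1-16^3C^2\,3^{-m}.
\]
Sum over an orthonormal basis of $E$, and then over the orbits of $32m$-rigid vectors. These give distinct cusps by Lemma~\ref{lem:split}. Proposition~\ref{prop:rigid} yields
\[
\liminf_{d\to\infty}\frac{\dim B'}{\binom{17}{i}c_8\psi_8(d)}\ge1-16^3C^2\,3^{-m}.
\]
Let $m\to\infty$.
\end{proof}

\section{The Main Theorem}\label{sec:main}

\begin{theorem}\label{thm:main}
One has $t_k(d)=0$ unless $20\le k\le36$, and $t_{36}(d)>0$ if $d$ is not squarefree. As $d\to\infty$, the following hold.
\begin{enumerate}
\item $t_k(d)=o(d^9)$ for $k\ne28$, and
\[
t_{28}(d)=c_9\sum_{f^2\mid d}\varphi(f)\,\psi_9(d/f^2)+o(d^9).
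\]
\item For $i=2,4,6$,
\[
t_{36-i}(d)\ge(1-o(1))\binom{17}{i}c_8\psi_8(d).
\]
\item For fixed $f\ge3$ and $0\le i\le7$,
\[
t_{36-i}(f^2d)\ge(1-o(1))\binom{17}{i}c_8\psi_8(d).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
The first sentence follows from Corollary~\ref{cor:formula} and Proposition~\ref{prop:36}.

For (1), insert Proposition~\ref{prop:middle} and \eqref{eq:mass} into Corollary~\ref{cor:formula}. The Euler characteristic of $\wO^+(L_{d/f^2})$ is twice that of $\wO(L_{d/f^2})$, so the cusps with invariant $f$ contribute the main term $c_9\varphi(f)\psi_9(d/f^2)$ to $t_{28}(d)$. For any $\eta>0$, the error at each of these cusps is at most $\eta(d/f^2)^9+O_\eta(1)$. Since $\sum_{f^2\mid d}\varphi(f)\le\sqrt d$, the total error is at most
\[
\eta\,d^9\sum_{f\ge1}\varphi(f)f^{-18}+O_\eta(\sqrt d).
\]
This proves (1) for $k\le35$. The same estimate covers $k=36$, since $t_{36}(d)\le\sum_Ih_c^1(M_I)$ by Theorem~\ref{thm:trop}.

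Part (2) follows from Proposition~\ref{prop:cusp} and the summand $M_d$ in Corollary~\ref{cor:formula}. For $i\ge1$, part (3) follows in the same way from a summand $M_d^+$ in the formula for $t_{36-i}(f^2d)$. For $i=0$ it follows from Proposition~\ref{prop:36}, since $h(d)\ge c_8\psi_8(d)$ by \eqref{eq:mass}.
\end{proof}

Theorem~\ref{thm:intro} follows, with $f=3$ in part (3). Numerically, $c_9\approx4.04\cdot10^{-16}$ and $c_8\approx2.65\cdot10^{-16}$.

\section{Example. K3 surfaces of degree $2$ and $8$}\label{sec:example}

For $d=1$ there are four lattices $N_v$, with root systems
\[
E_8^2A_1,\qquad D_{16}A_1,\qquad E_7D_{10},\qquad A_{17},
\]
see \cite{Sca}. Their orthogonal groups have orders
\[
4\,|W(E_8)|^2,\qquad2^{16}\cdot16!,\qquad2^9\cdot10!\cdot|W(E_7)|,\qquad2\cdot18!,
\]
and the reciprocals add up to $c_8$, as in \eqref{eq:mass}.

The space $F_2$ has one $0$-cusp, and the four cusps of $M_1$ give its four $1$-cusps. The $(-2)$-reflection group of $L_1$ has a fundamental polyhedron of finite volume \cite{Kon}. So $\Delta_1$ is the quotient of a compact convex polyhedron by a finite group, and it is rationally acyclic. Thus $F_2$ has no top-weight cohomology.

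The space $F_8$ has two $0$-cusps, with orbifolds $M_4$ and $M_1$. The four lattices above give four $1$-cusps incident to both. Proposition~\ref{prop:36} gives
\[
\dim\Gr^W_{38}H^{36}(F_8,\Q)\ge3 .
\]

\end{document}
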